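\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\CC{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\bL{{\mathbf L}}
\def\ep{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Eternal and quasi-periodic vortex sheets]{Eternal and quasi-periodic
vortex sheets: KAM theory for the Birkhoff--Rott equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
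We construct invariant tori for vortex sheets of the planar Euler equations
without surface tension. The motion is governed by the Birkhoff--Rott
equation, an ill-posed Hamiltonian equation whose nonlinearity has the same
order as its linear part.

We first find all the solutions that remain close to the circular sheet, in
the Lipschitz norm, for all real times. Up to translations and dilations they
fill a six dimensional manifold of analytic curves. Every solution that
remains close to the circle for positive times converges exponentially to one
of them.

We then show that most solutions in this manifold are quasi-periodic with
three frequencies. The circle is completely resonant and no external parameter
is used. Finally, we show that two nested sheets can oscillate
quasi-periodically with an arbitrarily large number of frequencies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

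We study the long time dynamics of closed vortex sheets in an ideal planar
fluid. The Kelvin--Helmholtz instability makes their initial value problem
ill-posed, and analytic sheets can become singular in finite time. We show that
there are nevertheless many analytic sheets that keep changing shape forever.
Theorem~\ref{thm:class} determines all the global solutions near the circle.
Theorems~\ref{thm:kam} and~\ref{thm:sym} show that they include quasi-periodic
and periodic motions. Theorem~\ref{thm:two} gives invariant tori of arbitrarily
large dimension for two sheets.

\subsection{Background and relations with earlier work}

De la Llave and Sire \cite{LS} showed that KAM theory does not require an
equation to define an evolution. Their theorem on whiskered tori, like the
invariant manifold theorems of \cite{L09,CL}, assumes that the nonlinearity has
lower order than the linear part. Their examples are long wave models of
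Boussinesq type, for which they verify the twist condition in the case of one
frequency. One would like to know whether quasi-periodic motions also occur in
the exact ill-posed free boundary problems of fluid mechanics. These are not
semilinear, and the vortex sheet is the basic example.

Analytic sheets exist for a short time \cite{SSBF}. They can develop
singularities, and the problem is ill-posed in Sobolev spaces
\cite{Moore,DR,CO}. The equation is elliptic in space and time, so that
solutions with a little regularity are analytic \cite{Lebeau,Wu}. The global
weak solutions of Delort \cite{Delort} are not known to remain sheets. Duchon
and Robert \cite{DR} constructed solutions for $t\ge0$ that converge to the flat
sheet.

For smooth closed curves, the global solutions that we have found in the
literature all move rigidly. G\'omez-Serrano, Park, Shi and Yao obtained
rotating sheets by a degenerate bifurcation from the circle \cite{GPSY2} and
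proved rigidity theorems \cite{GPSY1}. Rotating and traveling configurations
of small sheets are constructed in \cite{CQZ,Cuba}. With surface tension the
problem is well posed, and its long time behavior near the circle is studied in
\cite{MRS}.

Quasi-periodic solutions are known for several well posed free boundary
problems, such as water waves \cite{BBHM} and vortex patches \cite{BHM,HHR}. As
far as we know, the present paper gives the first such solutions of the
Birkhoff--Rott equation, the first closed sheets that are periodic in time
without moving rigidly, and the first classification of the global solutions
near a closed sheet. We do not treat the Boussinesq conjectures of \cite{LS}.

\subsection{Origin of the tools}

We reduce the equation to a center manifold. For elliptic problems this idea
is due to Kirchg\"assner \cite{Kir}, and Mielke developed its quasilinear and
Hamiltonian forms \cite{Mie88,Mie91}. It was combined with finite dimensional
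KAM theory for elliptic equations in \cite{Valls,PV}. Our Fourier estimate of
the nonlinearity is in the spirit of \cite{DR}. Weak non-degeneracy is treated
with additional parameters, following Herman and Sevryuk, and with the measure
estimates of Pyartli and R\"ussmann; see \cite{BHS,Fejoz,Rus}.

Two substantial results are quoted, the center manifold theorem of Vanderbauwhede and Iooss
(Theorem~\ref{thm:VI}) and the KAM theorem of P\"oschel (Theorem~\ref{thm:P}).
With this approach the curves are analytic, while the tori have a finite,
arbitrarily large, number of derivatives in the angles.

\subsection{Organization of the paper}

Section~\ref{sec:overview} describes the argument informally.
Section~\ref{sec:frame} contains the definitions and the statements.
Sections~\ref{sec:ham}--\ref{sec:unique} prove the classification.
Section~\ref{sec:KAM} establishes an abstract KAM result, which is applied to
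one sheet in Section~\ref{sec:one} and to two sheets in Section~\ref{sec:two}.

\section{Overview of the method}\label{sec:overview}

\subsection{The evolution equation}

We parameterize each closed sheet by $\alpha\in\TT=\RR/2\pi\ZZ$,
proportionally to circulation. Sheets $z_j(t,\alpha)\in\CC$ with circulations
$4\pi g_j>0$ obey the Birkhoff--Rott equation
\begin{equation}\label{BR}
\partial_t\bar z_j(t,\alpha)=\sum_l\frac{g_l}{\pi i}\,
\mathrm{p.v.}\!\int_0^{2\pi}\frac{d\beta}{z_j(t,\alpha)-z_l(t,\beta)} .
\end{equation}
Its smooth solutions define weak solutions of the Euler equations \cite{LNS}.
Except in Theorem~\ref{thm:two} and Section~\ref{sec:two} there is only one
sheet, and we rescale time so that $g=1$. Then $z=e^{i(\alpha+t)}$ is a
solution with a steady velocity field.

\subsection{The linearized equation}

A perturbation of the circle with wave number $n\ge1$ has frequencies
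\begin{equation}\label{disp}
n\pm\sqrt{n(2-n)} .
\end{equation}
The modes $n\ge3$ are hyperbolic, with rates comparable to $n$. After removing
translations, six real dimensions remain. All their frequencies equal $2$, and
the mode $n=2$ is a Jordan block. Thus the linearized equation has no
quasi-periodic solutions with two or more frequencies, and most of its center
solutions are unbounded.

\subsection{Outline of the proof}

In suitable norms, solving the linear equation in the hyperbolic directions
gains one full derivative. This is exactly what the nonlinearity loses, so
there is a local center manifold.

The main point is that orbits cannot leave this manifold. The dilation
invariant combination of the energy and the angular impulse is indefinite on
the phase space. On the center manifold it is approximately
\[
|u_1|^2+|p|^2+8|q|^4,\qquad (u_1,q,p)\in\CC^3,
\]
so it confines the orbits. The Jordan block is replaced by the oscillator
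$\ddot q+16|q|^2q=0$, whose two slow frequencies provide the non-degeneracy
needed for KAM theory.

To show that there are no other global solutions, even rough ones, we use that
the Hessian of the energy, as a form on $H^{1/2}$, depends continuously on the
curve in the Lipschitz norm.

\section{The precise framework for the results}\label{sec:frame}

\subsection{Solutions and normalizations}

Put $\zeta=e^{i\alpha}$ and $\zeta'=e^{i\beta}$, and denote by $\av{\cdot}$ the
average over $\alpha$ and $\beta$. For a curve
$z=\sum_{n\in\ZZ}a_n\zeta^{n+1}$ we set
\[
G=\frac{z(\alpha)-z(\beta)}{\zeta-\zeta'}=\sum_n a_nD_n,\qquad
D_n=\frac{\zeta^{n+1}-(\zeta')^{n+1}}{\zeta-\zeta'} .
\]
The Lipschitz distance from $z$ to the circular sheet is
\[
\Delta(z)=\inf_{\phi\in\RR}\|G-e^{i\phi}\|_{L^\infty(\TT^2)} .
\]
Smallness of $\Delta(z)$ does not exclude corners. Testing \eqref{BR} against
$\zeta^{n+1}$ and symmetrizing in $\alpha,\beta$ gives
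\begin{equation}\label{weak}
i\,\frac{d\bar a_n}{dt}=\av{D_n/G},\qquad n\in\ZZ .
\end{equation}

\begin{defi}
A \emph{solution} on a time interval is a continuous function $z(t,\alpha)$
with $\Delta(z(t))\le1/10$ that satisfies \eqref{weak}. It is \emph{eternal}
if the interval is $\RR$.
\end{defi}

For smooth curves \eqref{weak} is equivalent to \eqref{BR}. The center of
vorticity $a_{-1}$ is constant because $D_{-1}=0$. The enclosed area
$\pi\sum(n+1)|a_n|^2$ is constant by Lemma~\ref{lem:area}. Using translations
and the scaling $z\mapsto cz(t/c^2)$, we restrict to \emph{normalized}
solutions, for which $a_{-1}=0$ and the area is $\pi$.

A shift of $\alpha$ does not change the vorticity. We remove this freedom by
writing $a_n=e^{i(n+1)\phi}u_n$ with $u_0>0$. A normalized sheet is then
described by $u=(u_n)_{n\ne0,-1}$, and
\begin{equation}\label{u0}
u_0=\Big(1-\sum_{n\neq0}(n+1)|u_n|^2\Big)^{1/2}.
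\end{equation}
The sequence $u$ and the vorticity measure determine each other. The circle
is $u=0$.

\subsection{Spaces and splitting}

For $\rho\ge0$, let $X_{\rho,m}$ be the real Banach space of complex sequences
such that $e^{\rho|n|}(1+|n|)^mu_n\to0$ as $|n|\to\infty$, with norm
\[
\|u\|_{\rho,m}=\sup_n e^{\rho|n|}(1+|n|)^m|u_n| .
\]
It is an algebra under convolution when $m>1$. For $\rho>0$ its elements
describe analytic curves.

In Section~\ref{sec:ham} we show that the linearization at the circle consists
of $i\dot u_1=2u_1$ and, for $n\ge2$,
\begin{equation}\label{Bn}
i\frac{d}{dt}\binom{u_n}{\bar u_{-n}}=B_n(1)\binom{u_n}{\bar u_{-n}},\qquad
B_n(w)=\begin{pmatrix}w(n+1)&w-n\\ n-w&w(n-1)\end{pmatrix}.
\end{equation}
The eigenvalues of $B_n(w)$ are $nw\pm\sqrt{n(2w-n)}$. Let $\Pi^s$ and $\Pi^u$
be the projections on the decaying and the growing eigenvectors of the blocks
$n\ge3$. Let $\Pi^c$ be the projection on the modes $1,2,-2$. On its range we
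use the coordinates
\[
x=(u_1,q,p)\in\CC^3,\qquad q=\tfrac12(u_2+\bar u_{-2}),\qquad
p=-i(u_2-\bar u_{-2}).
\]

\subsection{Diophantine properties}

We write $\omega\in\cD(\gamma,\nu)$ if $|j\cdot\omega|\ge\gamma|j|^{-\nu}$ for
all nonzero integer vectors $j$. We call $\omega$ Diophantine if this holds for
some $\gamma,\nu>0$.

\begin{defi}
A \emph{KAM torus} of dimension $d$ and class $C^k$ is a $C^k$ embedding $K$ of
$\TT^d$ into the phase space such that, for some Diophantine $\omega\in\RR^d$,
all the curves $t\mapsto K(\theta+\omega t)$ are solutions.
\end{defi}

Our phase space consists of the sequences $u$. Hence the $d$ frequencies belong
to the motion of the fluid, and none comes from the parameterization of the
curve.

\subsection{Statement of the results}

Fix an integer $k\ge2$ and real numbers $\rho>0$, $m>2$.

\begin{thm}\label{thm:class}
There are $\delta,C>0$, a neighborhood $U$ of $0$ in $\CC^3$, and a $C^k$ map
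$\Psi:U\to X_{\rho,m}$ with $\Pi^c\Psi=0$ and $\Psi(x)=O(|x|^2)$, such that
$\cM=\{x+\Psi(x):x\in U\}$ has the following properties.
\begin{itemize}
\item[(a)] Every point $x+\Psi(x)$ of $\cM$ is the initial value of an eternal
solution. This solution stays in $\cM$ and satisfies
$\|u(t)\|_{\rho,m}\le C|x|^{1/2}$ for all $t\in\RR$.
\item[(b)] Every normalized eternal solution with
$\sup_t\Delta(z(t))\le\delta$ is one of the solutions in {\rm(a)}.
\item[(c)] For every normalized solution on $[0,\infty)$ with
$\sup_t\Delta(z(t))\le\delta$, there is a solution $y$ in $\cM$ such that
$\|u(t)-y(t)\|_{\ell^2}\le Ce^{-t}$ for $t\ge0$.
\item[(d)] For every small enough $v_0\in X_{0,m}$ with $\Pi^uv_0=0$, there is
exactly one solution as in {\rm(c)} with $(\Pi^c+\Pi^s)u(0)=v_0$.
\end{itemize}
\end{thm}

We identify $\cM$ with $U$ and use Lebesgue measure. The sets
\[
\cB_\ep=\{|u_1|<\ep^{3/2},\ |q|<\ep,\ |p|<\ep^2\}
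\]
form a basis of neighborhoods of the circle in $\cM$.

\begin{thm}\label{thm:kam}
Outside a subset whose relative measure tends to zero with $\ep$, every point
of $\cB_\ep$ lies on a KAM torus of dimension three and class $C^k$.
\end{thm}

The number three is optimal. The manifold $\cM$ is exact symplectic, so KAM
tori in it are isotropic (see Step~4 in Section~\ref{sec:KAM}), and by (b)
there are no others near the circle.

\begin{thm}\label{thm:sym}
Every solution in $\cM$ that is symmetric about the origin and close enough to
the circle is periodic up to a rotation. The non-circular ones that rotate
rigidly form two one-parameter families, modulo rotations. Arbitrarily close
to the circle there are solutions for which $u(t)$ is periodic and the motion
is not a rigid rotation.
\end{thm}

The existence of rigidly rotating sheets near the circle is the result of
\cite{GPSY2}.

For the last theorem, consider two nested sheets. The outer one has circulation
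$4\pi$ and encloses area $\pi$. The inner one has circulation $4\pi g$ and
encloses area $\pi r^2$. Each is described by a sequence as above. Two
concentric circles form a steady state.

\begin{thm}\label{thm:two}
For every even $d\ge2$ there is a nonempty open set of parameters
$(g,r)\in(0,\infty)\times(0,1)$ such that the following holds for almost every
parameter in it. Every neighborhood of the concentric circles in
$X_{\rho,m}\times X_{\rho,m}$ contains KAM tori of \eqref{BR} of dimension $d$
and class $C^k$. They fill a set of positive measure in a manifold of dimension
$2d$.
\end{thm}

\section{The Hamiltonian formulation}\label{sec:ham}

For $n\ge1$ we have
\[
D_n=\sum_{j=0}^n\zeta^j(\zeta')^{n-j},\qquad
D_{-n}=-\sum_{j=1}^{n-1}\zeta^{-j}(\zeta')^{j-n}.
\]
Thus, for every $n\in\ZZ$, $\pm D_n$ is a sum of $|n+1|$ distinct monomials of
degree $n$. It follows that
\begin{equation}\label{Did}
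\av G=a_0,\qquad \|G\|_{L^2}^2=\sum|n+1||a_n|^2,\qquad
\av{D_nD_{-n}}=1-n\quad(n\ge1).
\end{equation}
Equation \eqref{weak} reads $i\dot a_n=\partial\cH/\partial\bar a_n$, where
$\cH=-\av{\log|G|^2}$.

\subsection{Reduction by the area}

\begin{lem}\label{lem:area}
If $\Delta(z)\le1/10$, the series $\sum(n+1)a_n\av{D_n/G}$ converges
absolutely, with a universal bound, and its sum is $1$. Consequently the area
is constant along solutions.
\end{lem}

\begin{proof}
For $F\in L^2(\TT^2)$ let $F_n$ be its homogeneous part of degree $n$, and put
\[
|F|_*^2=\sum|n|\,\|F_n\|_{L^2}^2
=c\int_\RR\|F(\cdot+\tau,\cdot+\tau)-F\|_{L^2}^2\,\frac{d\tau}{\tau^2}.
\]
Since $z$ is Lipschitz, $|G|_*\le C$. The integral formula then gives
$|1/G|_*\le C$. As $a_n\av{D_n/G}=\av{G_n(1/G)_{-n}}$, the Cauchy--Schwarz
inequality proves the first assertion.

Clearly $\sum a_n\av{D_n/G}=1$. If $G$ is a trigonometric polynomial, then
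\[
\sum na_n\av{D_n/G}=-i\av{(\partial_\alpha+\partial_\beta)\log G}=0 .
\]
In general, let $G^j=\sum(1-|n|/j)_+G_n$. This is an average of translates of
$G$, so it takes values in the same disc. We have $|G^j-G|_*\to0$, and
$1/G^j\to1/G$ in $L^2$ with $|1/G^j|_*$ bounded. Hence the identity passes to
the limit.

Finally, $\frac{d}{dt}|a_n|^2=2\im(a_n\av{D_n/G})$. We multiply by $n+1$,
integrate in time and sum over $n$.
\end{proof}

Let $H(u)=\cH(u_0,u)$, with $u_0$ given by \eqref{u0}. Write
$\cH_n=-\overline{\av{D_n/G}}$ for the value of $\partial\cH/\partial\bar a_n$
at $(u_0,u)$.

\begin{lem}\label{lem:red}
Normalized solutions near the circle correspond, up to a constant shift of
$\alpha$, to solutions of
\begin{equation}\label{red}
i\dot u_n=\frac{\partial H}{\partial\bar u_n}
=\cH_n-(n+1)\frac{u_n}{u_0}\re\cH_0,\qquad n\ne0,-1 .
\end{equation}
\end{lem}

\begin{proof}
The substitution $a_n=e^{i(n+1)\phi}u_n$ turns \eqref{weak} into
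$i\dot u_n-(n+1)\dot\phi\,u_n=\cH_n$. For $n=0$ this says
\[
\dot\phi=-u_0^{-1}\re\cH_0,\qquad \dot u_0=\im\cH_0 ,
\]
and \eqref{red} follows. Conversely, given a solution of \eqref{red}, define
$\phi$ by the first of these equations. The second follows by differentiating
\eqref{u0}, since $\sum_{n\in\ZZ}(n+1)\im(\bar u_n\cH_n)=0$ by
Lemma~\ref{lem:area}.
\end{proof}

With $b=u/u_0$ and $F=\sum_{n\neq0}b_nD_n$ we have
\begin{equation}\label{Hb}
H=-\log u_0^2-2\re\av{\log(1+F)} .
\end{equation}
By \eqref{Did}, the quadratic part of $H$ is
\begin{equation}\label{H2}
H_2=\sum_{n\ne0}(n+1)|u_n|^2-2\sum_{n\ge2}(n-1)\re(u_nu_{-n}),
\end{equation}
which gives \eqref{Bn}. We write \eqref{red} as
\begin{equation}\label{AN}
\dot u=\cA u+\cN(u),
\end{equation}
where $\cA$ is the linear part.

\begin{remark}
For even $n$, the relation \eqref{disp} agrees with \cite[Lemma 3.2]{GPSY2}.
In \cite{MW} the circle is asserted to be linearly stable. The discrepancy
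arises because formula (2.29) there, derived for nonnegative Fourier indices,
is also used for negative ones.
\end{remark}

\subsection{Estimates on the nonlinearity}

Let $h^{\pm1/2}$ be the Hilbert spaces with norms
$\|u\|_{\pm1/2}^2=\sum_{n\ne0,-1}|n+1|^{\pm1}|u_n|^2$, and let
\[
\cC_\delta=\Big\{u\in h^{1/2}:\
\Big\|\sum_{n\ne0}u_nD_n\Big\|_{L^\infty}\le\delta\Big\}.
\]
By \eqref{Did}, this is a closed convex subset of the ball of radius $\delta$.
A normalized sheet satisfies $u\in\cC_{2\Delta(z)}$.

\begin{lem}\label{lem:N}
{\rm(i)} For $\rho\ge0$ and $m>2$, the map $\cN$ is real analytic from a
neighborhood of $0$ in $X_{\rho,m}$ to $X_{\rho,m-1}$, and it vanishes to
second order at $0$.

{\rm(ii)} For small $\delta$ and $u,u'\in\cC_\delta$,
\[
\|\cN(u)-\cN(u')\|_{-1/2}\le C\delta\,\|u-u'\|_{1/2}.
\]
\end{lem}

\begin{proof}
(i) The average $\av{D_nD_{n_1}\cdots D_{n_j}}$ vanishes unless
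$n+n_1+\dots+n_j=0$. Its modulus is at most $\prod_l|n_l+1|$, because a choice
of one monomial in each $D_{n_l}$ leaves at most one contributing monomial in
$D_n$. Therefore $|\av{D_nF^j}|$ is bounded by the value at $-n$ of the
$j$-fold convolution of the sequence $(|l+1||b_l|)_l$, and the same holds for
the associated multilinear maps. Since $X_{\rho,m-1}$ is an algebra,
$b\mapsto(\av{D_nF^j})_n$ is a homogeneous polynomial from $X_{\rho,m}$ to
$X_{\rho,m-1}$ of norm at most $C^j$. Now insert
$1/G=u_0^{-1}\sum_j(-F)^j$ in \eqref{red}.

(ii) The function $u_0$ is smooth near $0$ in $h^{1/2}$, with $Du_0(0)=0$. On
$\cC_\delta$ we have $G=1+O(\delta)$ uniformly on $\TT^2$. Put
$G_v=Du_0(u)v+\sum v_nD_n$. For directions $v,v'$ such that $G_v$ and $G_{v'}$
are bounded,
\[
D^2H(u)(v,v')=2\re\av{G^{-2}G_vG_{v'}-G^{-1}D^2u_0(u)(v,v')}.
\]
By \eqref{Did} and the Cauchy--Schwarz inequality, this differs from its value
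at $u=0$ by at most $C\delta\|v\|_{1/2}\|v'\|_{1/2}$. Take $v=u-u'$ and $v'$
finitely supported, and integrate along the segment from $u'$ to $u$.
\end{proof}

\section{The hyperbolic directions and the center manifold}\label{sec:hyp}

\subsection{Solution of the linearized equation}

For $n\ge3$ the matrices $B_n(1)/n$ have simple eigenvalues, and so does their
limit as $n\to\infty$. They are therefore diagonalized by uniformly bounded
matrices with uniformly bounded inverses. On $\ker\Pi^c$, the equation
$\dot y=\cA y+f$ becomes a family of scalar equations
\begin{equation}\label{diag}
\dot y_j=\lambda_jy_j+f_j,\qquad |\re\lambda_j|\ge\eta_0+cn_j,
\end{equation}
where $n_j$ is the wave number. Here we can take $\eta_0=1$ and $c=1/5$.

\begin{lem}\label{lem:hyp}
Consider a system \eqref{diag} and a positive weight with
$\varpi(t)\le e^{\eta_0|t-t'|}\varpi(t')$. If one of the right hand sides below
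is finite, there is a unique solution on $\RR$ for which the corresponding left
hand side is finite, and
\begin{align*}
\|\varpi y\|_{L^\infty(\RR,X_{\rho,m})}&\le
C\|\varpi f\|_{L^\infty(\RR,X_{\rho,m-1})},\\
\|\varpi y\|_{L^2(\RR,h^{1/2})}&\le C\|\varpi f\|_{L^2(\RR,h^{-1/2})}.
\end{align*}
In the first case, $y$ is continuous if $f$ is.
\end{lem}

\begin{proof}
The function $\varpi(t)e^{\lambda_jt}$ grows exponentially in one direction of
time, which gives uniqueness. According to the sign of $\re\lambda_j$, set
\[
y_j(t)=\int_{-\infty}^te^{\lambda_j(t-\tau)}f_j(\tau)\,d\tau
\quad\text{or}\quad
y_j(t)=-\int_t^{\infty}e^{\lambda_j(t-\tau)}f_j(\tau)\,d\tau .
\]
Young's inequality gives $\|\varpi y_j\|\le(cn_j)^{-1}\|\varpi f_j\|$, both in
$L^\infty(\RR)$ and in $L^2(\RR)$. In the first case we take a weighted
supremum over $j$, which commutes with the supremum over $t$. In the second we
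take a weighted sum of squares. If $f$ is continuous, its weighted coefficients
tend to zero uniformly on compact time intervals. The same is then true for
$y$, which proves continuity.
\end{proof}

\subsection{The reduced system}

We use the following result from \cite{VI}. For the statements on symmetries
and parameters see also \cite[Chapter 2]{HI}.

\begin{thm}\label{thm:VI}
Let $X\hookrightarrow Y$ be Banach spaces, $\cA:X\to Y$ a bounded linear map,
and $\cN:X\to Y$ a $C^k$ map defined near $0$, with $\cN(0)=0$ and $D\cN(0)=0$.
Let $\Pi^c:Y\to X$ be a bounded projection of finite rank that commutes with
$\cA$, and suppose that $\cA$ has imaginary spectrum on its range $X^c$.

Assume that there are $\eta_0,C>0$ with the following property. If
$0\le\eta\le\eta_0$, $f\in C(\RR,Y)$, $\Pi^cf=0$ and
$\|f(t)\|_Y\le e^{\eta|t|}$, then $\dot y=\cA y+f$ has a unique solution
$y\in C(\RR,X)$ with $\Pi^cy=0$ and $\|y(t)\|_X=O(e^{\eta|t|})$, and this
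solution satisfies $\|y(t)\|_X\le Ce^{\eta|t|}$.

Then there is a $C^k$ map $\Psi:X^c\to X\cap\ker\Pi^c$, with
$\Psi(x)=O(|x|^2)$, such that $x+\Psi(x)$ solves \eqref{AN} whenever $x(t)$ is
a small solution of
\begin{equation}\label{center}
\dot x=\cA x+\Pi^c\cN(x+\Psi(x)).
\end{equation}
The graph of $\Psi$ contains all the solutions that are small in $X$ for all
$t\in\RR$. The map $\Psi$ can be chosen to commute with a given group of
isometric linear symmetries. If the equation depends in a $C^k$ way on finitely
many parameters, such a graph exists for nearby parameters, and $\Psi$ is
jointly $C^k$. (Tangency to $X^c$ is asserted only at the original parameter.)
\end{thm}

By Lemmas~\ref{lem:N} and~\ref{lem:hyp}, the theorem applies with
$X=X_{\rho,m}$ and $Y=X_{\rho,m-1}$. Let $\cM$ be the graph of $\Psi$ over a
small neighborhood $U$ of $0$. Since $\cN$ is analytic, we can take $\Psi$ with
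as many derivatives as the later arguments require.

The form $\Omega(v,v')=2\sum\im(\bar v_nv_n')$ satisfies
$\Omega(\cA u+\cN(u),\cdot)=dH(u)$, and $X^c$ is $\Omega$-orthogonal to
$\ker\Pi^c$. The pull-back of $\Omega$ by $x\mapsto x+\Psi(x)$ is therefore a
symplectic form $\Omega|_{X^c}+O(|x|^2)$, and \eqref{center} is the Hamiltonian
system of $H|_\cM$ for this form.

Moser's proof of the Darboux theorem gives a change of variables
\begin{equation}\label{darboux}
x\mapsto x+O(|x|^3)
\end{equation}
that reduces the form to $\Omega|_{X^c}$. We use the primitive obtained by
radial integration. The change of variables then commutes with the linear
symmetries and depends smoothly on parameters, with a fixed loss of
derivatives.

\section{A Lyapunov function on the center manifold}\label{sec:lyap}

Rotations of the plane act by $R_\phi u=(e^{-in\phi}u_n)$. They preserve $H$
and $\cM$, and they are the Hamiltonian flow of $P=\sum n|u_n|^2$. Since
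$1-P=u_0^2(1+\sum|b_n|^2)$, formula \eqref{Hb} shows that the conserved
quantity $\cE=H+\log(1-P)$ is
\begin{equation}\label{E}
\cE=\log\Big(1+\sum_{n\neq0}|b_n|^2\Big)-2\re\av{\log(1+F)} .
\end{equation}

\begin{pro}\label{pro:E}
On the center manifold,
\[
\cE=|u_1|^2+|p|^2+4\re(u_1^2u_{-2})+8|q|^4
+O\big((|u_1|+|p|)|x|^3+|x|^5\big).
\]
\end{pro}

\begin{proof}
Let $\cE_j$ and $\Psi_j$ be the Taylor terms of degree $j$ of $\cE(u)$ and
$\Psi(x)$. We have
\[
\cE_2=\sum_{n\neq0}|u_n|^2-2\sum_{n\ge2}(n-1)\re(u_nu_{-n}),
\]
which does not couple $X^c$ with $\ker\Pi^c$. Hence the terms of degree two
and three of $\cE(x+\Psi(x))$ are
\[
\cE_2(x)=|u_1|^2+|p|^2,\qquad
\cE_3(x)=-2\re\big(\av{D_1^2D_{-2}}u_1^2u_{-2}\big)=4\re(u_1^2u_{-2}).
\]
The term of degree four is $Q(\Psi_2(x))$, where
\[
Q(y)=\cE_4(x)+\cE_2(y)+D\cE_3(x)y,\qquad y\in\ker\Pi^c .
\]
It remains to evaluate it when $u_1=p=0$. By rotation invariance we may assume
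that $u_2=u_{-2}=q$ is real.

The Hamiltonian vector field $V$ of $\cE$ is a combination of those of $H$ and
$P$, so it is tangent to $\cM$. That is, $(\mathrm{Id}-\Pi^c)V=D\Psi\,\Pi^cV$.
At our point the linear part of $V$ vanishes, so the right hand side is
$O(|q|^3)$. The quadratic part of the left hand side is therefore zero. This
says that $\Psi_2(x)$ is a critical point of $Q$.

Put $T=\zeta/\zeta'+1+\zeta'/\zeta$. Then $D_2=\zeta\zeta'T$,
$D_{-2}=-(\zeta\zeta')^{-1}$ and $D_{-4}=-(\zeta\zeta')^{-2}T$, so that
\[
\av{D_2^2D_{-2}^2}=\av{T^2}=3,\quad \av{D_2^2D_{-4}}=-\av{T^3}=-7,\quad
\av{D_{-2}^2D_4}=1 .
\]
The factor $u_0^{-1}$ in $b$ contributes to $\cE_4(x)$ a multiple of
$\cE_2(x)=0$. Thus \eqref{E} gives
$\cE_4(x)=-\frac12(2q^2)^2+\frac12\cdot6\cdot3\,q^4=7q^4$, and
\[
Q(y)=7q^4+\cE_2(y)-2q^2\re y_4+14q^2\re y_{-4}.
\]
The form $\cE_2$ is non-degenerate on each block $n\ge3$. At the critical point
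only $y_{\pm4}$ can be nonzero, and
\[
y_4-3y_{-4}=q^2,\qquad y_{-4}-3y_4=-7q^2 .
\]
So $y_4=\frac52q^2$ and $y_{-4}=\frac12q^2$. The critical value is
$(7-1-5+7)q^4=8q^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}\,{\rm(a)}]
Proposition~\ref{pro:E} implies that, on $\cM$,
\[
\cE=(1+O(|x|))\,(|u_1|^2+|p|^2+8|q|^4).
\]
Hence $c|x|^4\le\cE\le C|x|^2$ in a small ball. Let $U$ be the subset of this
ball where $\cE<e_0$. For small $e_0$ it is relatively compact in the ball and
invariant under \eqref{center}. Orbits in $U$ therefore exist for all times,
and $c|x(t)|^4\le C|x(0)|^2$.
\end{proof}

\begin{remark}
The Hamiltonian $|p|^2+8|q|^4$ gives $\ddot q+16|q|^2q=0$. The circular orbits
$q=ae^{\pm4iat}$ correspond to sheets $|z|\approx1+2a\cos2\alpha$ with angular
velocity approximately $1\mp2a$. These are the slopes of the branches found in
\cite[Section 3]{GPSY2}, which is an independent check of the coefficient $8$.
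\end{remark}

\section{Uniqueness and convergence}\label{sec:unique}

We prove the rest of Theorem~\ref{thm:class} in two settings at once.
\begin{itemize}
\item[(I)] $X=X_{0,m}$ and $Y=X_{0,m-1}$. The symbol $\bL$ denotes bounded
continuous functions of time. The map $\tilde\cN$ is $\cN$ composed with the
radial retraction onto the ball of radius $\delta_0$.
\item[(II)] $X=h^{1/2}$ and $Y=h^{-1/2}$. The symbol $\bL$ denotes square
integrable functions of time. The map $\tilde\cN$ is $\cN$ composed with the
nearest point projection onto $\cC_{\delta_0}$.
\end{itemize}
By Lemma~\ref{lem:N}, in both cases $\tilde\cN:X\to Y$ has global Lipschitz
constant $O(\delta_0)$, and $\tilde\cN(0)=0$.

\begin{lem}\label{lem:three}
Let $f(t,\cdot):X\to Y$ have a small enough Lipschitz constant, with $f$
continuous in $t$ in case {\rm(I)} and measurable in case {\rm(II)}. Consider
$\dot u=\cA u+f(t,u)$ with one of the following choices of interval, weight
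and datum:
\begin{itemize}
\item[(P1)] $t\in\RR$, $\varpi=e^{-|t|}$, $\Pi^cu(0)=v_0$;
\item[(P2)] $t\ge0$, $\varpi=e^{-t}$, $(\Pi^c+\Pi^s)u(0)=v_0$;
\item[(P3)] $t\in\RR$, $\varpi=e^{t}$, no datum (we put $v_0=0$).
\end{itemize}
If $\varpi f(\cdot,0)\in\bL(Y)$, there is a unique solution with
$\varpi u\in\bL(X)$, and
\[
\|\varpi u\|_{\bL(X)}\le C\|v_0\|_X+C\|\varpi f(\cdot,0)\|_{\bL(Y)} .
\]
\end{lem}

\begin{proof}
By the contraction principle it is enough to treat $f$ independent of $u$. The
hyperbolic components are handled by Lemma~\ref{lem:hyp}. In (P2) the stable
integrals start at $0$, and we add $e^{t\cA}\Pi^sv_0$. The center component is
\[
e^{t\cA}\Pi^cv_0+\int_0^te^{(t-\tau)\cA}\Pi^cf\,d\tau
\]
in (P1) and (P2), and it is $-\int_t^\infty e^{(t-\tau)\cA}\Pi^cf\,d\tau$ in
(P3). With the weights included, these kernels are bounded by
$C(1+|t-\tau|)e^{-|t-\tau|}$, so Young's inequality applies. In (P3),
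uniqueness holds because no nonzero center solution of $\dot u=\cA u$ decays
exponentially.
\end{proof}

Fix $\delta_0$ so that Lemma~\ref{lem:three} applies to $\tilde\cN$. Decrease
$e_0$ so that $\tilde\cN=\cN$ on $\cM$ in both settings.

\begin{lem}\label{lem:phase}
Suppose that $\dot u=\cA u+\tilde\cN(u)$ on $[0,\infty)$ and that
$\mu=\|e^{-t}u\|_{\bL(X)}$ is small. Then there is a solution $y$ in $\cM$ with
$|\Pi^cy(0)|\le C\mu$ and $\|e^t(u-y)\|_{\bL(X)}\le C\mu$ on $[0,\infty)$.
\end{lem}

\begin{proof}
Let $\chi(t)$ be smooth, equal to $0$ for $t\le0$ and to $1$ for $t\ge1$. Let
$v$ be the solution of (P3) with
\[
f(t,v)=\tilde\cN(\chi u+v)-\chi\tilde\cN(u)-\chi'u .
\]
Since $f(\cdot,0)$ is supported in $[0,1]$, we get
$\|e^tv\|_{\bL(X)}\le C\mu$. The integral formula for $\Pi^cv$ gives
$|\Pi^cv(0)|\le C\mu$. The function $y=\chi u+v$ solves
$\dot y=\cA y+\tilde\cN(y)$ on $\RR$, and $e^{-|t|}y\in\bL(X)$. By uniqueness
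in (P1), it is the solution in $\cM$ with center datum $\Pi^cv(0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}\,{\rm(b)--(d)}]
Take $\delta$ small compared with $\delta_0$ and with the size of $U$. A
normalized solution with $\Delta(z(t))\le\delta$ stays in $\cC_{2\delta}$. It
is thus bounded by $2\delta$ in $h^{1/2}$, and it solves the truncated equation
in setting (II).

If it is eternal, uniqueness in (P1) identifies it with the solution in $\cM$
that has the same center datum. This proves (b).

If it is defined for $t\ge0$, apply Lemma~\ref{lem:phase} in setting (II). The
function $e^t(u-y)$ is bounded in $L^2(h^{1/2})$. By the equation, its
derivative is bounded in $L^2(h^{-1/2})$. Hence it is bounded in
$L^\infty(\ell^2)$, which proves (c).

For (d), solve (P2) for the truncated equation in setting (I). Then
$\mu\le C\|v_0\|_{0,m}$. Lemma~\ref{lem:phase} and part (a) give
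$\|u(t)\|_{0,m}\le C\|v_0\|_{0,m}^{1/2}$ for all $t\ge0$. For small $v_0$ the
truncation is therefore inactive and $\Delta(z(t))\le\delta$. Uniqueness
follows from (P2) in setting (II).
\end{proof}

By (b), the germ of $\cM$ at the circle does not depend on $k$, $\rho$ or $m$.

\section{A KAM theorem with parameters and fast frequencies}\label{sec:KAM}

We need a finitely differentiable KAM theorem that allows a degenerate
frequency map and an arbitrarily large constant part of the frequency. We
deduce it from the following form of \cite[Theorem A]{Pos}.

\begin{thm}\label{thm:P}
Given $N\ge2$, $\nu>N-1$ and $k$, there is $k'$ with the following property.
Let $H^0$ be real analytic near $y_0\in\RR^N$, with invertible Hessian at
$y_0$, and let $B$ be a small enough ball centered at $y_0$. For all
$\gamma,\eta>0$ there is $\delta>0$ such that, if $\lambda\in\RR^N$ and
$\|f\|_{C^{k'}(\TT^N\times B)}<\delta$, there is an embedding
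\[
\mathcal T:\TT^N\times\tfrac12B\to\TT^N\times B,\qquad
\|\mathcal T-\mathrm{Id}\|_{C^k}<\eta,
\]
for which $t\mapsto\mathcal T(\vartheta+\omega t,y)$ is an orbit of the
Hamiltonian $\lambda\cdot y+H^0(y)+f$ whenever
$\omega=\lambda+\nabla H^0(y)\in\cD(\gamma,\nu)$.
\end{thm}

The constants in \cite{Pos} depend on the integrable part only through its
width of analyticity and bounds for its Hessian and the inverse of its Hessian.
This is why $\delta$ does not depend on $\lambda$.

\begin{pro}\label{pro:KAM}
Given $d\ge1$, $d'\ge0$ and $k$, there is $k'$ with the following property. Let
$h(I,\xi)$ be real analytic on a connected open set
$D\subset\RR^d\times\RR^{d'}$. Assume that the functions
\begin{equation}\label{indep}
1,\ \partial_{I_1}h,\ \dots,\ \partial_{I_d}h
\end{equation}
are linearly independent. Let $D'$ be open with compact closure in $D$, and let
$\eta>0$. There is $\delta>0$ such that the following holds for all
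$\lambda\in\RR^d$ and all $f$ with $\|f\|_{C^{k'}(\TT^d\times D')}<\delta$. For
$(\theta,I,\xi)\in\TT^d\times D'$ outside a set of measure less than $\eta$,
the point $(\theta,I)$ lies on a KAM torus, of dimension $d$ and class $C^k$,
of the Hamiltonian
\[
\lambda\cdot I+h(I,\xi)+f(\theta,I,\xi).
\]
\end{pro}

\begin{proof}
Put $J=(I,\xi)$, $N=2(d+d')$ and $\nu=N^2$. We may assume $k\ge N$.

\medskip
{\bf Step 1: Enlarging the system.}
The spaces $\mathrm{span}\{e^{\kappa J_l}\}_l$, for $\kappa>0$, have direct
sum. So a finite dimensional space of functions meets all but finitely many of
them trivially. We use this twice. First we add to $h$ a function
$\sum_le^{\kappa'\xi_l}$, which does not affect the motion, so that $1$ and all
the components of $\nabla_Jh$ are independent. Then we choose $\kappa$ so that
$1$ and the $N$ components of
\[
W^0(J)=\big(\nabla_Jh(J),\,e^{\kappa J_1},\dots,e^{\kappa J_{d+d'}}\big)
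\]
are independent. Introduce new actions $\mu\in\RR^{d+d'}$ and auxiliary angles
conjugate to $\xi$ and $\mu$, and set
\[
H^0(J,\mu)=h(J)+\sum_l\mu_le^{\kappa J_l}.
\]
The Hessian of $H^0$ is invertible, and $\nabla H^0(J,0)=W^0(J)$. For the
Hamiltonian $\lambda\cdot I+H^0+f$, the variables $\xi$ and $\mu$ are first
integrals. On $\mu=0$, the variables $(\theta,I)$ solve the original system.

\medskip
{\bf Step 2: A sublevel estimate.}
Let $V_j(J)$ be the span of the derivatives of $W^0$ at $J$ of orders
$1,\dots,j$. Suppose that $V_j$ and $V_{j+1}$ have the same generic dimension.
Then $V_j$ is constant near a generic point, so $W^0$ takes values in a
translate of it, and $V_j=\RR^N$ by Step~1. It follows that $V_N=\RR^N$ outside
a proper analytic subset of $D$.

Let $B'$ be a closed ball in $D$ that avoids this subset. If $W$ is close
enough to $W^0$ in $C^N(B')$, then
\begin{equation}\label{sublevel}
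\big|\{J\in B':|e\cdot W(J)+a|<\sigma\}\big|\le C\sigma^{1/N}
\end{equation}
for all unit vectors $e$, all $a\in\RR$ and all $\sigma>0$. Indeed, near each
pair $(J,e)$, some directional derivative of $e\cdot W$, of an order $j$
between $1$ and $N$, is bounded away from zero. On lines in that direction we
use the elementary fact that $|\varphi^{(j)}|\ge1$ on an interval implies
$|\{|\varphi|<\sigma\}|\le C_j\sigma^{1/j}$. Compactness then gives
\eqref{sublevel}.

Take $e=j/|j|$ and $\sigma=\gamma|j|^{-\nu-1}$, and sum over
$j\in\ZZ^N\setminus\{0\}$. We find that
$(\lambda,0)+W(J)\in\cD(\gamma,\nu)$ outside a subset of $B'$ of measure at
most $C\gamma^{1/N}$, uniformly in $\lambda$ and $W$.

\medskip
{\bf Step 3: Tori of the enlarged system.}
Up to an arbitrarily small measure, $D'$ is covered by finitely many balls
$B'=\{J:(J,0)\in\frac14\overline B\}$ as in Step~2, where $B$ is centered on
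$\{\mu=0\}$, lies over $D'$, and is small enough for Theorem~\ref{thm:P}. It
suffices to treat one of them. Fix $\gamma$ small, then $\delta$ small, and let
$\mathcal Y$ be the action component of $\mathcal T^{-1}$. For each
$\theta\in\TT^d$, evaluate $\nabla H^0\circ\mathcal Y$ at the point with angles
$(\theta,0)$ and actions $(J,0)$. The resulting map $W(J)$ is close to $W^0$ in
$C^N(B')$. By Step~2, for $J$ outside a set of measure $C\gamma^{1/N}$, this
point lies on a KAM torus $K=\mathcal T(\cdot,y)$ of the enlarged system.

\medskip
{\bf Step 4: Projection.}
Orbits are dense in this torus, so $\xi$ is constant and $\mu=0$ on it. By a
remark of Herman, the torus is isotropic: the pull-back of the symplectic form
is invariant under a minimal translation flow, hence constant, and it is exact.
So the torus is Lagrangian.

The Hamiltonian fields of $\xi_l$ and $\mu_l$, which translate the auxiliary
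angles, are therefore tangent to it. They commute with the flow, so their
pull-backs by $K$ are constant vector fields. Since the angular part of $K$ is
homotopic to the identity, averaging shows that these pull-backs are the same
coordinate translations. Hence the $(\theta,I)$ components of $K$ depend only
on the first $d$ angles. They are $C^1$ close to a flat torus and define the
required KAM torus. Fubini's theorem completes the proof.
\end{proof}

\section{Construction of quasi-periodic solutions for one sheet}\label{sec:one}

\subsection{Normal form and scaling}

We use the coordinates \eqref{darboux}, in which Hamilton's equations are
\[
i\dot u_1=\partial_{\bar u_1}H,\qquad \dot q=\partial_{\bar p}H,\qquad
\dot p=-\partial_{\bar q}H .
\]
Rotations still act linearly, so their Hamiltonian is exactly
\[
P=|u_1|^2+2L,\qquad L=|u_2|^2-|u_{-2}|^2=-2\im(\bar qp).
\]
The expansion in Proposition~\ref{pro:E} is unchanged, since $D\cE_2$ vanishes
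on $\{u_1=p=0\}$.

The cubic term of $\cE$ has the form $\re(u_1^2(c_1\bar q+c_2\bar p))$.
Differentiation along the flow of $|u_1|^2+|p|^2$ acts on these polynomials by
the invertible map $(c_1,c_2)\mapsto(-2ic_1,\,c_1-2ic_2)$. So the time one map
of one of them removes the cubic term. This map commutes with rotations and
fixes every point of $\{u_1=0\}$. The total change of variables satisfies
\begin{equation}\label{Phi}
\Phi(x)=x+O(|u_1||x|+|x|^3).
\end{equation}
With $h_0=|p|^2+8|q|^4$, we obtain
\begin{equation}\label{NF}
\cE\circ\Phi=|u_1|^2+h_0+Z(x)+O(|x|^5),
\end{equation}
where $Z$ is a quartic form that vanishes on $\{u_1=p=0\}$.

The map $S_\ep(u_1,q,p)=(\ep^{3/2}u_1,\ep q,\ep^2p)$ multiplies the symplectic
form by $\ep^3$. Recall that $H=\cE+P+O(P^2)$. In the time variable $\ep t$,
the scaled motion has Hamiltonian
\begin{equation}\label{scaled}
\ep^{-4}H\circ\Phi\circ S_\ep=\frac2\ep\,(|u_1|^2+L)+h_0(q,p)+f_\ep .
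\end{equation}
Here $f_\ep=\ep^{-4}\mathcal R\circ S_\ep$, where $\mathcal R$ is the sum of $Z$, of
$P^2/2$, and of a function vanishing to fifth order at $0$. Each monomial of $Z$
gains a factor $O(\ep^{9/2})$ under $S_\ep$, and $P^2$ gains $\ep^6$. So
$f_\ep=O(\ep^{1/2})$ on bounded sets, with any prescribed finite number of
derivatives. The same holds for $(\ep\partial_\ep)^jf_\ep$, because
$\ep\partial_\ep$ acts on $f_\ep$ as a first order differential operator in $x$
whose coefficients do not depend on $\ep$.

\subsection{The non-degeneracy condition}

The Hamiltonian $h_0$ describes planar motion in a central quartic potential.
Remove the circular orbits and the set $\{L=0\}$, which have measure zero. Each
of the two remaining components has analytic action-angle variables, with the
radial action $I_1>0$ and $I_2=L$. We write $h_0=h(I_1,I_2)$.

By scaling, $\partial_1h$ and $\partial_2h$ are homogeneous of degree $1/3$.
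The ratio $|\partial_2h/\partial_1h|$ is the angle between successive apsides
divided by $\pi$. It tends to $1/\sqrt6$ at the circular orbits and to $1/2$ at
the radial orbits \cite[\S8]{Arnold}, so it is not constant. Hence $1$,
$\partial_1h$ and $\partial_2h$ are linearly independent.

As third action we take $I_3=|u_1|^2+L$. This is a unimodular change from
$(I_1,I_2,|u_1|^2)$.

\subsection{End of the proof of Theorem~\ref{thm:kam}}

We use the scale as a parameter. For $0<\xi<1$ define $\ep(\xi)$ by
$2/\ep(\xi)=2/\ep+\xi$. At scale $\ep(\xi)$, the Hamiltonian \eqref{scaled} is
\[
\frac2\ep I_3+\big(h(I_1,I_2)+\xi I_3\big)+f_{\ep(\xi)} .
\]
The functions \eqref{indep} are $1,\partial_1h,\partial_2h,\xi$, and they are
independent. Since $\ep'(\xi)=-\ep(\xi)^2/2$, the last term tends to zero with
$\ep$ in $C^{k'}$ on compact sets, including its derivatives in $\xi$.

Apply Proposition~\ref{pro:KAM}, with $\lambda=(0,0,2/\ep)$, on an exhaustion
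of the two components. The pairs $(x,\xi)\in\cB_2\times(0,1)$ for which $x$ is
not on a KAM torus are contained in a set of measure $o(1)$ as $\ep\to0$.
Choose $\xi$ so that the corresponding slice has measure $o(1)$. Then
$\Phi(\cB_{2\ep(\xi)})$ is covered by KAM tori up to a set of measure
$o(\ep^9)$. By \eqref{Phi}, the map $\Phi^{-1}$ moves the points of $\cB_\ep$
by $O(\ep^{5/2})$, so $\cB_\ep\subset\Phi(\cB_{2\ep(\xi)})$. Since
$|\cB_\ep|=\pi^3\ep^9$, the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:sym}}

The symmetric sheets are the fixed points of $R_\pi$. In $\cM$ they form the
set $\{u_1=0\}$. Let $\Sigma_\ep$ be the level set
$\{\ep^{-4}\cE\circ\Phi\circ S_\ep=1\}$ in this subspace. By \eqref{NF}, it
converges in $C^2$ to $\Sigma_0=\{h_0=1\}$. Its quotient by rotations is a
compact surface. The flows of $H$ and $\cE$ induce the same flow on this
surface. That flow preserves $L$, and its equilibria are the critical points
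of $L$.

For $\ep=0$ the critical points are the two circular orbits. In the gauge $q>0$
we have
\[
L^2=4q^2\big(1-8q^4-(\re p)^2\big),
\]
so they are a non-degenerate maximum and a non-degenerate minimum of $L$.
Hence $L$ has exactly two critical points for small $\ep$. They give the two
rigidly rotating families. All the other orbits on the surface lie on regular
level curves, so they are periodic.

Consider the point of $\Sigma_\ep$ with $p=0$ and $q>0$. It has $P=0$ and is
not a critical point. Under the flow of $\cE$, it first returns to its rotation
orbit after a time $T_\ep$, rotated by an angle $\phi_\ep$. Both $\ep T_\ep$
and $\phi_\ep$ are continuous up to $\ep=0$, and $\ep T_\ep$ has a positive
limit. On $\{P=0\}$, the flow of $H$ is the flow of $\cE$ composed with $R_t$.
The solution is therefore periodic whenever $T_\ep+\phi_\ep\in2\pi\ZZ$. This
continuous function tends to infinity as $\ep\to0$, so the condition holds
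along a sequence $\ep\to0$. \qed

\section{Application to two nested sheets}\label{sec:two}

We now prove Theorem~\ref{thm:two}. We restrict to configurations that are
invariant under rotation by $2\pi/3$, which removes the resonant modes of the
inner sheet.

\subsection{Formal considerations}

Write the outer and the inner sheet as
\[
z_2=\sum_{n\in3\ZZ}u_n\zeta^{n+1},\qquad z_1=r\sum_{n\in3\ZZ}v_n\zeta^{n+1},
\]
with $u_0$ and $v_0$ given by \eqref{u0}. Up to a constant, the energy is
\[
\widehat H=H(u)+g^2H(v)-2g\av{\log|z_2(\alpha)-z_1(\beta)|^2}.
\]
The last term is invariant under separate shifts of $\alpha$ and $\beta$. The
proof of Lemma~\ref{lem:red} therefore applies to each curve, and \eqref{BR}
becomes
\[
i\dot u_n=\partial\widehat H/\partial\bar u_n,\qquad
igr^2\dot v_n=\partial\widehat H/\partial\bar v_n .
\]
The interaction equals
\[
-4g\re\Big(\av{\log(z_2/\zeta)}-\sum_{j\ge1}\frac1j\av{z_1^j}\av{z_2^{-j}}\Big).
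\]
For small $r$, the series for its gradient converges in the algebra
$X_{\rho,m}$. So Lemma~\ref{lem:N}\,(i) remains valid, with analytic dependence
on $g,r>0$. The quadratic part of the interaction is
\[
2g\sum_{n\ne0}(n+1)|u_n|^2+4g\sum_{n>0}\re\big(u_nu_{-n}-nr^nu_nv_{-n}\big).
\]

\subsection{Linearization around the concentric circles}

Put $w=1+2g$. For $n=3,6,\dots$, the vector
$y=(u_n,\bar u_{-n},v_n,\bar v_{-n})$ satisfies, to first order,
$i\dot y=\mathbf B_ny$, where
\[
\mathbf B_n=\begin{pmatrix}B_n(w)&0\\0&gr^{-2}B_n(1)\end{pmatrix}
+\begin{pmatrix}0&0&0&-2gnr^n\\0&0&0&0\\0&0&0&0\\2nr^{n-2}&0&0&0\end{pmatrix}.
\]
Let $2w$ range over a compact subinterval of $(3d/2,\,3d/2+3)$, and let $r$ be
small. The first matrix has eigenvalues
\[
nw\pm\sqrt{n(2w-n)},\qquad gr^{-2}\big(n\pm i\sqrt{n(n-2)}\big).
\]
Their mutual distances are at least $cn$, and the diagonalizing matrices and
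their inverses are uniformly bounded. The second matrix is $O(r)$, uniformly in
$n$. Hence $\mathbf B_n$ has simple eigenvalues within $O(r)$ of those listed,
and it also has a uniformly bounded diagonalization.

Since $\mathbf B_n$ is real, simple real eigenvalues stay real. We obtain $d$
real frequencies $\omega_n^\pm(w,r)$, for $n=3,6,\dots,3d/2$. All the other
eigenvalues have imaginary part at least $cn$ in modulus. So \eqref{diag} holds
for some $\eta_0,c>0$, and Theorem~\ref{thm:VI} applies.

\subsection{The non-degeneracy condition}

\begin{lem}\label{lem:indep}
The functions $1$ and $\omega_n^\pm(w,r)$, $n=3,6,\dots,3d/2$, are linearly
independent on every nonempty open subset of the above parameter range.
\end{lem}

\begin{proof}
Let $\chi_w(\omega)=(\omega-nw)^2-n(2w-n)$ be the characteristic polynomial of
$B_n(w)$, and put $\sigma=r^2\omega/g$. The eigenvalue equation of
$\mathbf B_n$ is
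\[
\chi_w(\omega)\chi_1(\sigma)
+4n^2r^{2n}\big(\omega-w(n-1)\big)(\sigma-n-1)=0 .
\]
Since $\chi_1(0)=2n(n-1)$, for bounded $\omega$ it reads
\[
\chi_w(\omega)=\frac{2n(n+1)}{n-1}\,r^{2n}\big(\omega-w(n-1)\big)+O(r^{2n+2}).
\]
Thus $\omega_n^\pm$ extend analytically across $r=0$, and
\begin{align}
\omega_n^\pm(w,0)&=nw\pm\sqrt{n(2w-n)},\label{om0}\\
\omega_n^++\omega_n^-&=2nw+\frac{2n(n+1)}{n-1}\,r^{2n}+O(r^{2n+2}).\label{omsum}
\end{align}
Suppose that $c_0+\sum(c_n^+\omega_n^++c_n^-\omega_n^-)=0$ on an open set. By
analyticity the relation holds down to $r=0$. The functions $1$, $w$ and
$\sqrt{2w-n}$ are independent, because the square roots have distinct branch
points. So \eqref{om0} gives $c_0=0$, $c_n^+=c_n^-$ and $\sum nc_n^+=0$. By
\eqref{omsum}, the smallest $n$ with $c_n^+\ne0$ would then leave a nonzero
term of order $r^{2n}$. Hence all the coefficients vanish.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:two}}

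Let $\xi=(w,r)$ vary in a small ball $\Xi$ around a point with $r>0$.
Theorem~\ref{thm:VI} gives center manifolds $\cM_\xi$ of dimension $2d$ that
contain the origin. The tangent space of $\cM_\xi$ at the origin is invariant
under the linearization, with spectrum close to the imaginary axis. It is
therefore the sum of the eigenspaces of the $\omega_n^\pm$.

On the block $n$, the symplectic form is twice the imaginary part of the
Hermitian form $\Gamma=\mathrm{diag}(1,-1,gr^2,-gr^2)$, and
$\Gamma\mathbf B_n$ is real symmetric. An eigenvector of a simple real
eigenvalue is thus $\Gamma$-orthogonal to the other eigenvectors, and it is not
$\Gamma$-null. We normalize its $\Gamma$-square to $\pm1$, and we conjugate the
corresponding coordinate if the sign is negative. After the change
\eqref{darboux}, we obtain canonical coordinates $x\in\CC^d$ on $\cM_\xi$, with
as many derivatives in $(x,\xi)$ as we need, in which
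\[
\widehat H=\sum_{j=1}^d\omega_j(\xi)|x_j|^2+O(|x|^3).
\]
Up to sign, the $\omega_j$ are the functions $\omega_n^\pm$.

Set $x_j=\ep\sqrt{I_j}\,e^{-i\theta_j}$ with $I\in(1,2)^d$. The Hamiltonian in
the variables $(\theta,I)$ is
\[
\ep^{-2}\widehat H=\omega(\xi)\cdot I+O(\ep),
\]
with the error measured in $C^{k'}$. By Lemma~\ref{lem:indep},
Proposition~\ref{pro:KAM} applies with $\lambda=0$. Choose $\ep_l\to0$ so that
the exceptional subset of $\TT^d\times(1,2)^d\times\Xi$ at scale $\ep_l$ has
measure less than $2^{-l}$. By Fubini's theorem, for almost every $\xi$ the
measures of the $\xi$-slices of these sets are summable. For such $\xi$ and all
large $l$, KAM tori of size $O(\ep_l)$ fill a set of positive measure in
$\cM_\xi$. The corresponding solutions consist, at every time, of two disjoint
analytic Jordan curves. \qed

\end{document}
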